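\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oZ}{\overline{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title{Fully nonlinear curvature flows through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a regularity theorem, valid through all singularities, for embedded hypersurfaces moving by any smooth, concave, elliptic speed of degree one which vanishes on the boundary of its cone of definition. The arrival time is $C^{1,1}$ and twice differentiable everywhere. At every singular point the tangent flow is a unique round cylinder or sphere of multiplicity one. The singular set is stratified by subsets of $C^1$ submanifolds and has finite Hausdorff measure in the optimal dimension. For the mean curvature flow these are theorems of White and of Colding and Minicozzi. Our proof needs neither a variational structure nor a convexity estimate. It rests on a monotonicity formula for the non-collapsing ratio, integrated against the heat kernel of the linearized flow.
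\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^{n+1}$, $n\geq2$, be a bounded domain with smooth boundary, and let $M_0=\partial\Omega$ move by
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=-F\nu .
\end{equation}
Here $\nu$ is the outward normal and $F$ is a symmetric function of the principal curvatures $\kappa_1\leq\dots\leq\kappa_n$, defined on an open, convex, symmetric cone $\Gamma$ which contains the positive cone. Our standing hypothesis is:
\begin{enumerate}[label=(H)]
\item $F$ is smooth, positive, concave and homogeneous of degree one, satisfies $\partial F/\partial\kappa_i>0$, and extends continuously by zero to $\partial\Gamma$. The principal curvatures of $M_0$ lie in $\Gamma$.
\end{enumerate}
Examples are the mean curvature $H$, the speeds $(\sigma_k/\sigma_l)^{1/(k-l)}$, $0\leq l<k\leq n$, on the $k$th G\aa rding cone, and the $k$-harmonic mean $\big(\sum_{i_1<\dots<i_k}(\kappa_{i_1}+\dots+\kappa_{i_k})^{-1}\big)^{-1}$ on the cone $\{\kappa_1+\dots+\kappa_k>0\}$. Our aim is to continue these flows until they disappear and to describe their singularities.

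For $F=H$ this is well understood. The level set flow of \cite{CGG,ES} has a small singular set and cylindrical tangent flows, by the work of White \cite{Wh1,Wh2}. Haslhofer and Kleiner \cite{HK} later derived this from the non-collapsing estimate of Andrews \cite{An}. Colding and Minicozzi proved that the tangent flows are unique \cite{CM1}, that the singular set is rectifiable \cite{CM2}, and that the arrival time is twice differentiable \cite{CM3}. All of this depends on Huisken's monotonicity formula \cite{Hu}.

Andrews, Langford and McCoy \cite{ALM} proved interior non-collapsing for smooth flows by concave speeds. They proposed it as a tool for the singularities of non-convex solutions, where the monotonicity formula and the convexity estimate were both missing. Brendle and Huisken \cite{BH} used it to construct a flow with surgery for the two-harmonic mean. For general concave speeds, Langford and Lynch \cite{LL} obtained sharp one-sided pinching estimates. Lynch proved a convexity estimate for speeds close to $H$ \cite{Ly1} and classified convex ancient solutions of type I for a class of speeds \cite{Ly2}, and Sheng and Zhu \cite{SZ} proved exterior non-collapsing for certain perturbations of $H$. Apart from the surgery construction, these results concern smooth flows. For a fully nonlinear speed we know of no earlier regularity theory for the weak flow of a non-convex hypersurface, and no uniqueness theorem for non-compact tangent flows.

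The \emph{arrival time} of the flow is the function $u$ with $M_t=\{u=t\}$. Since $F=1/|Du|$, equation \eqref{flow} becomes
\begin{equation}\label{arrival}
F\big(-D^2u|_{\nu^\perp}\big)=1\quad\text{for some unit vector $\nu$ with }Du=-|Du|\nu .
\end{equation}
In this form it also makes sense at critical points. Let $m_0$ be the least $m$ for which $(0,\dots,0,1,\dots,1)$, with $m$ ones, lies in $\Gamma$. For $m_0\leq m\leq n$ let $c_m$ be the value of $F$ at this vector, and let $\cP_m$ be the set of orthogonal projections of $\RR^{n+1}$ of rank $m+1$. For $P\in\cP_m$,
\[
U_P(y)=-\frac{|Py|^2}{2c_m}
\]
is the arrival time of a shrinking cylinder $\mathbb S^m\times\RR^{n-m}$ with axis $\ker P$.

\begin{definition}
The \emph{singular set} of $u\in C^1(\overline\Omega)$ is $S=\{Du=0\}$, and the \emph{regular set} is $\cR=\overline\Omega\setminus S$. The \emph{rescalings} of $u$ are $u_{x,r}(y)=r^{-2}(u(x+ry)-u(x))$. For $x\in\cR$, the \emph{interior sphere curvature} $\oZ(x)$ is the reciprocal of the radius of the largest open ball in $\{u>u(x)\}$ with $x$ on its boundary.
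\end{definition}

We can now state the main theorem.

\begin{theorem}\label{main}
Assume \textup{(H)}. There is exactly one $u\in C^{1,1}(\overline\Omega)$ which vanishes on $\partial\Omega$, and which at every point of $\Omega$ is twice differentiable and satisfies \eqref{arrival}. It has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On $\cR$ the function $u$ is smooth, with $|D^ku|\leq C_k|Du|^{2-k}$ for $k\geq2$. Its level sets there move by \eqref{flow}, satisfy $\oZ\leq CF$, and have principal curvatures in a fixed closed subcone of $\Gamma\cup\{0\}$. They agree with the smooth embedded solution while that exists.
\item $S$ is a disjoint union $S_{m_0}\cup\dots\cup S_n$, and for each $x_0\in S_m$ there is $P\in\cP_m$ such that
\[
u_{x,r}\to U_P\qquad\text{as $r\to0$ and $x\to x_0$ with $x\in S_m$.}
\]
The convergence is in $C^1_{\rm loc}(\RR^{n+1})$ and is smooth away from $\ker P$. In particular the tangent flow at $x_0$ is a unique cylinder of multiplicity one, and $D^2u(x_0)=-P/c_m$.
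\item Each $S_{m_0}\cup\dots\cup S_m$ is compact. Near each of its points, $S_m$ lies in a $C^1$ submanifold of dimension $n-m$. In particular $\cH^{n-m_0}(S)<\infty$.
\end{enumerate}
\end{theorem}

No inverse-concavity is assumed, so the flows need not preserve convexity (compare \cite{AMZ}). The size of the singular set in space-time follows at once.

\begin{corollary}\label{cor}
Let $d=n-m_0$; thus $d=n-k$ for $(\sigma_k/\sigma_l)^{1/(k-l)}$ and $d=k-1$ for the $k$-harmonic mean. The set $\{(x,u(x)):x\in S\}$ has finite $d$-dimensional parabolic Hausdorff measure. If $d\geq1$, the set of singular times has $\cH^{d/2}$-measure zero. If $d\leq2$, then $M_t$ is smooth for almost every $t$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor}]
For $x,y\in S$ we have $|u(x)-u(y)|\leq C|x-y|^2$, so the first claim follows from (iii). If $x\neq y$ tend to $x_0$ in $S_{m_0}$, then by (ii) every limit of $(y-x)/|y-x|$ is a critical point of $U_P$, hence a zero of $U_P$. Thus $|u(x)-u(y)|=o(|x-y|^2)$ uniformly on the compact set $S_{m_0}$. This set has finite $\cH^d$-measure and the other strata are $\cH^d$-null, so $\cH^{d/2}(u(S))=0$ if $d\geq1$. If $d=0$ then $S$ is finite.
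\end{proof}

Write $A$ for the second fundamental form, $\Delta_F=\dot F^{ij}\nabla_i\nabla_j$ and $|A|_F^2=\dot F^{ij}A_{ik}A_{kj}$. As in \cite{ALM}, a central role is played by the \emph{linearized flow}
\begin{equation}\label{lin}
\partial_t\phi=\Delta_F\phi+|A|_F^2\phi .
\end{equation}
It is satisfied by $F$, and by $\langle K,\nu\rangle$ for each Killing field $K$. While the flow is smooth, each point $x$ determines probability measures $\mu^x_t$ on $M_t$, $t\leq u(x)$, such that $(\phi/F)(x)=\int(\phi/F)\,d\mu^x_t$ for all solutions $\phi$ of \eqref{lin}. In Section \ref{sec:mono} we construct these measures for all $x\in\cR$ and show that they lose no mass at singularities. The following then takes the place of Huisken's formula.

\begin{theorem}\label{mono}
The function $Q=\oZ^2/F^2+(|A|+H)/F$ is bounded on $\cR$. There is $c>0$ such that, for all $x\in\cR$ and $0\leq t\leq t'\leq u(x)$,
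\[
\int Q\,d\mu^x_{t'}+c\int_t^{t'}\!\!\int\frac{|\nabla A|^2}{F^2}\,d\mu^x_\tau\,d\tau\leq\int Q\,d\mu^x_t .
\]
\end{theorem}

Below, $c$ and $C$ denote positive constants depending only on $F$ and $\Omega$.

\section{Interlude: Non-collapsing for weak solutions}\label{sec:weak}

A weak solution has at first neither normals nor curvatures, so we need a form of non-collapsing which involves only the values of $u$. We obtain one from a maximum principle for a function of several points. Its precedents are the concavity maximum principle of Korevaar \cite{Ko}, the viscosity arguments of Alvarez, Lasry and Lions \cite{ALL}, and the pairing of tangent spaces by reflection in \cite{An,ALM}.

We first extend the speed. Put $N=|A|+H$, a convex non-decreasing function of the curvatures. Fix any $C_0>\max_{M_0}N/F$ and let $\Gamma_0=\{\kappa\in\Gamma:N\leq C_0F\}$. Concavity and symmetry give $H\geq nF/c_n>0$ on $\Gamma$. So by (H) the convex cone $\Gamma_0$ meets the unit sphere in a compact subset of $\Gamma$.

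\begin{lemma}\label{ext}
There is a symmetric concave function $\hat F$ on $\RR^n$, homogeneous of degree one and smooth away from $0$, with $\partial\hat F/\partial\kappa_i$ bounded between positive constants, such that $\hat F=F$ near $\Gamma_0$ and $\{\hat F>0,\ N\leq C_0\hat F\}=\Gamma_0$.
\end{lemma}

\begin{proof}
Let $\Gamma_1=\{\kappa\in\Gamma:N<2C_0F\}$ and $F_1(\kappa)=\inf_{\kappa'\in\Gamma_1}\langle DF(\kappa'),\kappa\rangle$. Then $F_1$ is concave and uniformly increasing on $\RR^n$, and equals $F$ on $\Gamma_1$. For small $\delta>0$ the function $F_1+\delta(\delta H-\dist(\cdot,\Gamma_0))$ is also concave and uniformly increasing. It is larger than $F_1$ on $\Gamma_0$ and smaller than $F_1$ outside $\Gamma_1\cup\{0\}$. Average its compositions with linear maps close to the identity, using a smooth weight invariant under conjugation by permutations. This gives a symmetric function $F_2$ with the same properties which is smooth away from $0$.

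Let $\hat F$ be $\min\{F_1,F_2\}$, with the minimum replaced by a smooth, concave, homogeneous, non-decreasing function in a sufficiently thin cone about the positive diagonal of $\RR^2$. Then $\hat F=F$ near $\Gamma_0$ and $\hat F=F_2$ near the complement of $\Gamma_1\cup\{0\}$. The last assertion holds because $\Gamma_0$ is open and closed in the convex set $\{\hat F>0,\ N\leq C_0\hat F\}$.
\end{proof}

From now on we write $F$ for $\hat F$. We show in Section \ref{sec:mono} that the curvatures never leave $\Gamma_0$.

A continuous function is a \emph{viscosity subsolution} of \eqref{arrival} if every smooth $\phi$ touching it from above satisfies $F(-D^2\phi|_{\nu^\perp})\leq1$ at the contact point, for some unit $\nu$ with $D\phi=-|D\phi|\nu$. For \emph{supersolutions}, $\phi$ touches from below and the inequality is reversed. The basic theory is standard \cite{CGG,CIL,ES}. In particular, a subsolution $v$ lies below a supersolution $w$ on a bounded domain if it does so on the boundary. Indeed, at an interior maximum of $(1-\delta)v(x)-w(y)-k|x-y|^4$, the theorem on sums gives $1-\delta\geq1$ if $x\neq y$, and the supersolution inequality gives $0\geq1$ if $x=y$.

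With $L_0=1/\min_{M_0}F$, the function $L_0\dist(\cdot,\partial\Omega)$ is a supersolution, and $0$ is a subsolution. Perron's method gives a unique viscosity solution $u$ between them. Extended by zero, $u$ is a subsolution on $\RR^{n+1}$, and comparison with translates shows that it is $L_0$-Lipschitz. Comparison with shrinking spheres gives
\begin{equation}\label{sphere}
u\geq t+\frac{R^2-|\cdot-o|^2}{2c_n}\ \text{ in }B_R(o),\qquad\text{if $B_R(o)\subset\Omega$ and $u\geq t$ on $\partial B_R(o)$.}
\end{equation}
If the smooth embedded flow exists on $[0,t_1]$, with arrival time $\tilde u$, then $u=\tilde u$ on the region swept out and $u>t_1$ inside $M_{t_1}$. To see this, compare $u$ with $g(\tilde u)$, where $g(0)=0$ and either $0\leq g'\leq1$ with $g$ constant near $t_1$, or $g'\geq1$ with $g\to\infty$ at $t_1$. We fix such a $t_1>0$.

\begin{proposition}\label{nc}
There is $\Lambda>0$ such that, for all $x,y\in\RR^{n+1}$ and $\lambda\in[0,1]$,
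\begin{equation}\label{NC}
u(\lambda x+(1-\lambda)y)\leq\max\{u(x),u(y)\}+\Lambda\lambda(1-\lambda)|x-y|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Write $z=\lambda x+(1-\lambda)y$. For every point $o$,
\begin{equation}\label{var}
\lambda(1-\lambda)|x-y|^2=|x-z||y-z|=\lambda|x-o|^2+(1-\lambda)|y-o|^2-|z-o|^2 .
\end{equation}
The hypersurfaces $M_t$, $t\leq t_1$, have interior tangent balls of some fixed radius $R_0$. Suppose $t=\max\{u(x),u(y)\}\leq t_1$ and that $z$ is at distance $\rho>0$ from $\{u\leq t\}$. Then $z$ lies at depth $\rho$ in a ball $B_R(o)\subset\{u>t\}$ with $R=\max\{R_0,\rho\}$, so \eqref{var} is at least $R_0\rho$. Since $u(z)\leq t+L_0\rho$, inequality \eqref{NC} holds in this case with $\Lambda=L_0/R_0$.

Suppose that \eqref{NC} fails elsewhere for this $\Lambda$. Let $u^+$ and $u^-$ be sup- and inf-convolutions of $u$, within $\eps$ of $u$. They are Lipschitz, $u^+$ is a semiconvex subsolution, and $u^-$ is semiconcave and is a supersolution where $u>t_1/2$. Let $\chi$ be a smoothing of the maximum of two numbers, equal to the maximum when they differ by at least $\eps$, whose partial derivatives $\alpha,\beta$ are non-negative with sum $1$. For a small fixed $\delta>0$, the supremum of
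\[
W(x,y,\lambda)=(1-\delta)u^+(z)-\chi(u^-(x),u^-(y))-\Lambda\lambda(1-\lambda)|x-y|^2
\]
stays above a positive constant as $\eps\to0$. It is attained, because sliding $x$ or $y$ towards $z$ outside the support of $u^-$ does not decrease $W$. For small $\eps$, a maximum point has $x\neq y$, $0<\lambda<1$ and $\max\{u(x),u(y)\}>t_1$.

The function $W$ is semiconvex near this point. By the theorems of Jensen and Alexandrov \cite[Appendix]{CIL}, the point is a limit of points where $u^+$ is twice differentiable at $z$, $u^-$ is twice differentiable at $x$ and $y$, $DW\to0$ and $D^2W\leq o(1)$. Along a subsequence the gradients of $(1-\delta)u^+$ at $z$ and of $u^-$ at $x,y$ have limits $p_z,p_x,p_y$. Define $o$ by $p_z=-2\Lambda(z-o)$. By \eqref{var} the first order conditions are
\[
\alpha p_x=-2\Lambda\lambda(x-o),\qquad\beta p_y=-2\Lambda(1-\lambda)(y-o),\qquad|x-o|=|y-o|=:R .
\]
As $R>0$, we have $\alpha,\beta>0$. Hence $|u^-(x)-u^-(y)|\leq\eps$, and $u^-$ is a supersolution near both $x$ and $y$. Translating $x$ and $y$ together, and using the one-sided bounds for $D^2u^\pm$, shows that the three Hessians stay bounded. We may assume that they converge to quadratic forms $T_z,T_x,T_y$. With $\nu_x=(x-o)/R$, $\nu_y=(y-o)/R$ and some unit vector $\nu_z$ satisfying $z-o=|z-o|\nu_z$, we get
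\begin{equation}\label{three}
F(-T_z|_{\nu_z^\perp})\leq1-\delta,\qquad F(-T_x|_{\nu_x^\perp})\geq1,\qquad F(-T_y|_{\nu_y^\perp})\geq1 .
\end{equation}
Vary $x$ in a direction $\xi\perp\nu_x$, $y$ in a direction $\eta\perp\nu_y$, and $\lambda$ arbitrarily. By \eqref{var}, the second order condition is
\begin{equation}\label{second}
T_z(\zeta)+2\Lambda|\zeta|^2\leq\alpha T_x(\xi)+\beta T_y(\eta)+2\Lambda\big(\lambda|\xi|^2+(1-\lambda)|\eta|^2\big)
\end{equation}
for all $\zeta\in\lambda\xi+(1-\lambda)\eta+\RR e$, where $e=(x-y)/|x-y|$.

The three normals lie in the span of $e$ and some unit vector $e'\perp e$. For each of them choose a unit vector $\tau\perp\nu$ in this plane with $\langle\tau,e'\rangle=|\langle\nu,e\rangle|$. We have $\langle\nu_x,e\rangle=-\langle\nu_y,e\rangle>0$, and $\theta=|\langle\nu_z,e\rangle|/\langle\nu_x,e\rangle$ satisfies
\[
|2\lambda-1|\leq\theta\leq1 .
\]
Indeed, if $z\neq o$ then $\theta=|2\lambda-1|R/|z-o|$ and $|2\lambda-1|R\leq|z-o|\leq R$, while if $z=o$ then $\lambda=\frac12$ and $\nu_x=e$. So there are unit vectors $a,b\in\RR^2$ with $\lambda a+(1-\lambda)b=(\theta,0)$. For $v\perp e,e'$ and $s\in\RR$ we may therefore take
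\[
\zeta=v+s\tau_z,\qquad\xi=v+s(a_1\pm a_2)\tau_x,\qquad\eta=v+s(b_1\pm b_2)\tau_y
\]
in \eqref{second}. When we average over the two choices of sign, the terms containing $\Lambda$ cancel, and
\[
T_z(v+s\tau_z)\leq\alpha\sum_\pm\frac{1\pm a_1}2\,T_x(v\pm s\tau_x)+\beta\sum_\pm\frac{1\pm b_1}2\,T_y(v\pm s\tau_y).
\]
The right side is a convex combination of forms isometric to $T_x|_{\nu_x^\perp}$ and $T_y|_{\nu_y^\perp}$. Since $F$ is monotone and concave, \eqref{three} gives $1-\delta\geq1$, a contradiction.
\end{proof}

Suppose $u$ is differentiable at $x$ with $p=Du(x)\neq0$. Letting $\lambda\to1$ in \eqref{NC} gives $\langle p,y-x\rangle\leq\Lambda|y-x|^2$ whenever $u(y)\leq u(x)$. This is the usual form of non-collapsing:
\begin{equation}\label{ball}
B_{|p|/2\Lambda}\big(x+p/2\Lambda\big)\subset\{u>u(x)\}.
\end{equation}

\section{The curvature estimate}

The ball in \eqref{ball} controls the flow from one side only. We now show that \eqref{NC} supplies control from the other side: if the flow has passed through a fine net of points near a plane, then soon afterwards it has passed through a continuous graph. This allows an improvement of flatness in the manner of Savin \cite{Sa}.

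We use the following result of L.~Wang \cite{Wa}. Suppose $G(y,t,T)$ is uniformly elliptic and convex in the matrix $T$, vanishes at $T=0$, and is H\"older continuous in $(y,t)$ with constant at most $C|T|$. Then continuous viscosity solutions of $f_t=G(y,t,D^2f)$ satisfy interior parabolic $C^{2,\alpha}$ estimates in terms of $\sup|f|$, for some $\alpha>0$.

\begin{proposition}\label{reg}
We have $u\in C^{1,1}(\overline\Omega)$. On $\cR$ the function $u$ is smooth, and $|D^ku|\leq C_k|Du|^{2-k}$ for $k\geq2$.
\end{proposition}

\begin{proof}
Let $x_0$ be a point of differentiability with $p=Du(x_0)\neq0$. We claim that on $B_{c|p|}(x_0)\cap\overline\Omega$ the function $u$ is smooth, has no critical points, and satisfies $|D^ku|\leq C_k|p|^{2-k}$. This suffices. Indeed, the points $x_0$ then form an open set on which $|D^2u|\leq C$ and $|Du|$ is at most $C$ times the distance to the complement in $\overline\Omega$. So the vector field equal to $Du$ on this set and to zero elsewhere is Lipschitz, and it equals $Du$ almost everywhere.

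We may assume $u(x_0)\geq t_1/2$. Let $v=u_{x_0,r}$ with $r=\eps_0|p|/2\Lambda$, where $\eps_0$ is a small constant to be chosen last. Then $v$ satisfies \eqref{NC} with the same $\Lambda$. Use coordinates $(y,s)\in\RR^n\times\RR$ in which $p$ points downwards, and write $\cC_\rho=\{|y|<\rho,\ |t|<\rho^2\}$. With $L$ as in Step 1 below, define
\[
f(y,t)=\min\{s\geq-1:v(y,s)\leq t\}\quad\text{on }\cC_L .
\]
By \eqref{ball} and \eqref{sphere}, $2c_nv\geq-2s/\eps_0-|y|^2-s^2$ wherever the right side is positive. Thus $f\geq-C\eps_0$ and $f(0,0)=0$. Also $f$ is lower semicontinuous and decreasing in $t$, and $v(y,f(y,t))=t$. For small $\eps_0$ the graphs of $f$ lie in the rescaled copy of $\Omega$.

For graphs, equation \eqref{flow} reads
\begin{equation}\label{graph}
f_t=G(Df,D^2f),\qquad G(q,T)=-F\big(-(I+q\otimes q)^{-1/2}\,T\,(I+q\otimes q)^{-1/2}\big).
\end{equation}
Here $G$ is convex and homogeneous in $T$, and uniformly elliptic for $|q|\leq2$. The function $f$ is a viscosity supersolution of \eqref{graph}. For if $\psi$ touches $f$ from below, then $v(y,\psi(y,t))\geq t$ nearby. As $v$ is Lipschitz and $f$ is decreasing, $\psi_t<0$ at the contact point. So $\phi(y,\psi(y,t))=t$ defines a function $\phi$ touching $v$ from below, and the inequality for $\phi$ is $\psi_t\geq G(D\psi,D^2\psi)$.

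Applying \eqref{NC} $n$ times gives a second property. If the points $(y_i,f(y_i,t))$, $0\leq i\leq n$, form a set of diameter at most $\rho$, then
\begin{equation}\label{hull}
v\leq t+n\Lambda\rho^2\quad\text{on their convex hull.}
\end{equation}
Steps 1 and 2 apply equally to all translates and parabolic rescalings of $f$ and $v$. In them $\ell$ denotes an affine function of $y$ with $|D\ell|\leq1$.

\smallskip
\emph{Step 1. There are constants $L$, $C_1\geq1$ and $\delta_1$ such that, if $f\geq\ell$ on $\cC_L$ and $\inf_{\cC_1}(f-\ell)<\delta\leq\delta_1$, then $f-\ell\leq C_1\delta$ on $\cC_1$.}

Fix a small $\eta>0$. For $|y_0|<2$, $t\geq-2$ and $0<\sigma_0<1$ let
\[
\psi=\sigma^{-\beta}e^{-\gamma|y-y_0|^2/\sigma}-b,\qquad\sigma=t+2+\sigma_0,\qquad b=\tfrac12\,4^{-\beta}e^{-9\gamma}.
\]
If first $\gamma$ and then $\beta$ is large, then $\psi_t<G(q,D^2\psi)$ for all $|q|\leq2$. We have $\psi\geq b$ on $\cC_1$. Choose $L$ so that $\psi<0$ when $|y|=L-1$, and $\sigma_0$ so that $\psi(\cdot,-2)<0$ outside $B_\eta(y_0)$. Put $C_1=\sigma_0^{-\beta}/b$. For small $\delta_1$, the function $\ell+\delta\psi/b$ is a strict subsolution of \eqref{graph}. It exceeds $f$ somewhere in $\cC_1$, so by comparison it does so somewhere in $B_\eta(y_0)\times\{-2\}$. Thus every ball $B_\eta(y_0)$ contains a point where $f(\cdot,-2)-\ell\leq C_1\delta$.

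Each $y\in B_1$ is therefore a convex combination of $n+1$ such points within distance $C(n)\eta$ of $y$. If $\eta$ and then $\delta_1$ are small, \eqref{hull} applies with $n\Lambda\rho^2\leq1$. It gives $f(y,t)\leq\ell(y)+C_1\delta$ for $t\geq-1$, as required.

Suppose now that $\omega=\osc_{\cC_L}(f-\ell)\leq\delta_1$. Add a constant to $\ell$ so that $\inf_{\cC_L}(f-\ell)=0$. Either $f-\ell\geq\omega/2C_1$ on $\cC_1$, or Step 1 gives $f-\ell\leq\omega/2$ there. In both cases
\begin{equation}\label{osc}
\osc_{\cC_1}(f-\ell)\leq\Big(1-\frac1{2C_1}\Big)\osc_{\cC_L}(f-\ell).
\end{equation}

\emph{Step 2. There are $\theta,\eps_1\in(0,1)$ such that, if $|f-\ell|\leq\eps\leq\eps_1$ on $\cC_1$, then $|f-\ell'|\leq\eps\theta/2$ on $\cC_\theta$ for some affine $\ell'$ with $|D\ell'-D\ell|\leq C\eps$.}

Consider any sequence $f_j,v_j,\ell_j$ satisfying the hypothesis with $\eps_j\to0$ and $D\ell_j\to q$. By \eqref{osc}, applied about every point at all scales down to $C\eps_j$, a subsequence of $(f_j-\ell_j)/\eps_j$ converges locally uniformly to a continuous function $w$. It is a supersolution of $w_t=G(q,D^2w)$.

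To see that it is also a subsolution, let $g_j$ be the piecewise affine interpolant of $f_j(\cdot,-\frac34)$ on a fixed fine triangulation covering $B_{3/4}$. Then $|g_j-\ell_j|\leq\eps_j$, and $v_j\leq-\frac12$ on the graph of $g_j$ by \eqref{hull}. On $\cC_{1/2}$ put
\[
\bar f_j(y,t)=\max\{s\leq g_j(y):v_j(y,s)\geq t\}.
\]
This function is upper semicontinuous, and $f_j\leq\bar f_j<g_j$. If $\psi$ touches it from above then $v_j(y,\psi(y,t))\leq t$ nearby, so as before $\bar f_j$ is a subsolution of \eqref{graph}. The vertical segment from $f_j(y,t)$ to $g_j(y)$ has length at most $2\eps_j$, so $v_j\leq t+\Lambda\eps_j^2$ on it by \eqref{NC}. Hence
\[
\bar f_j(y,t+2\Lambda\eps_j^2)\leq f_j(y,t).
\]
It follows that $(\bar f_j-\ell_j)/\eps_j\to w$ locally uniformly too, and $w$ is a solution on $\cC_{1/2}$. By Wang's estimate, $w$ is within $\theta/4$ of an affine function of bounded slope on $\cC_\theta$, for a small fixed $\theta$. Step 2 follows by contradiction.

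\smallskip
\emph{Step 3.} By Step 1, $|f|\leq C\eps_0$ on $\cC_1$. Fix $\eps_0$ so small that Step 2 can be iterated indefinitely about every point of $\cC_{1/2}$. Then $f$ is continuous there, and $Df$ exists, is bounded by $1$ and satisfies a uniform H\"older estimate. The graphs of $f(\cdot,t)$ fill an open set, in which they are the level sets of $v$. So $f$ is a viscosity solution of \eqref{graph}. Regarding $Df$ as a coefficient, we obtain a uniform $C^{2,\alpha}$ bound on $\cC_{1/4}$.

Differentiating $v(0,f(0,t))=t$ gives $f_t(0,0)=-\eps_0/2\Lambda$. Thus $f_t\leq-\eps_0/4\Lambda$ on a cylinder of definite size, where the argument of $F$ therefore stays away from $0$. Schauder theory bounds all derivatives of $f$ on a smaller cylinder, and hence all derivatives of $v$ on a ball of definite size. This proves the claim.
\end{proof}

On $\cR$ the level sets now form a smooth solution of \eqref{flow} with $t=u$. By Proposition \ref{reg} and \eqref{ball},
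\begin{equation}\label{bounds}
cF\leq\kappa_n\leq\oZ\leq CF,\qquad|A|\leq CF,\qquad|\nabla F|\leq CF^2 .
\end{equation}

\section{The monotonicity formula}\label{sec:mono}

On $\cR$ consider the operator
\[
\cL=\Delta_F+2\dot F^{ij}\nabla_i\log F\,\nabla_j-\partial_t,\qquad\text{for which}\quad\cL\frac\phi F=\frac1F\big(\Delta_F+|A|_F^2-\partial_t\big)\phi .
\]
Since $Du=-\nu/F$, we have, for every Killing field $K$,
\begin{equation}\label{identities}
\cL\langle K,Du\rangle=0,\qquad\cL|Du|=\frac{|A|_F^2}F\geq cF,\qquad\cL\log F=\frac{\dot F^{ij}\nabla_iF\nabla_jF}{F^2}-|A|_F^2 .
\end{equation}
The next lemma keeps a gradient term which is discarded in \cite{ALM}. That term was exploited for other purposes in \cite{Br,LL}.

\begin{lemma}\label{pointwise}
The function $Q$ is bounded and continuous on $\cR$, and $\cL Q\geq c|\nabla A|^2/F^2$ in the viscosity sense. Also $\cL(N/F)\geq0$.
\end{lemma}

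\begin{proof}
At $x\in\cR$, either $\oZ=\kappa_n$, or the largest interior ball touches the level set at a second point $y$. Such a $y$ is regular by \eqref{sphere}. As on a smooth compact hypersurface, it follows that $\oZ$ is continuous. We claim that if a smooth $\phi$ touches $\oZ$ from above at $x$, then
\begin{equation}\label{Zineq}
(\Delta_F+|A|_F^2-\partial_t)\phi\geq c|\nabla\phi|^2/F\quad\text{at }x.
\end{equation}

Suppose there is a second contact point $y$. The computation in \cite[Section 3]{ALM} uses only smoothness near $x$ and $y$, so it applies here. With $v$ the tangential part at $x$ of $2(x-y)/|x-y|^2$, it gives
\[
\nabla\phi=-(\oZ-A)v,\qquad(\Delta_F+|A|_F^2-\partial_t)\phi\geq2\dot F\big((\oZ-A)v,v\big);
\]
the right side is the term evaluated in the last lemma of that section (see also \cite[Section 2]{LL}). Since $0\leq\oZ-A\leq CF$ and $A$ commutes with $\dot F$, this yields \eqref{Zineq}.

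Suppose instead that $\oZ=\kappa_n$, and take a principal frame $\{e_i\}$. Along the geodesic in the direction $e_n$, the squared distance to the centre of the ball has a minimum at $x$, and its second derivative vanishes there. So does its third derivative, which means $\nabla_nA_{nn}=0$. Given $v\perp e_n$, extend $e_n$ to a unit tangent field $\xi$ with $\nabla_n\xi=v$ and $\nabla_i\xi=0$ for $i<n$ at $x$. Then $\phi$ touches $A(\xi,\xi)$ from above, so $\nabla_i\phi=\nabla_iA_{nn}$ and $\nabla\phi\perp e_n$. The evolution equation
\begin{equation}\label{evolA}
(\nabla_t-\Delta_F-|A|_F^2)A_{ij}=\ddot F(\nabla_iA,\nabla_jA),
\end{equation}
the concavity of $F$ and the Codazzi identity give
\[
(\Delta_F+|A|_F^2-\partial_t)\phi\geq\dot F^{nn}\big(4\langle\nabla\phi,v\rangle-2\langle(\kappa_n-A)v,v\rangle\big).
\]
Taking $v=c\nabla\phi/F$ proves \eqref{Zineq}.

For $z=\oZ/F\in[c,C]$ this says $\cL z\geq c|\nabla z+z\nabla\log F|^2$. Hence, in the viscosity sense,
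\[
\cL z^2\geq c|\nabla z+z\nabla\log F|^2+c|\nabla z|^2\geq c|\nabla\log F|^2 .
\]
Next put $\hat A=A/|A|$. Since $N$ is non-decreasing and $F$ is concave, \eqref{evolA} gives
\[
\cL(N/F)\geq F^{-1}\dot F^{ij}\ddot N(\nabla_iA,\nabla_jA)\geq c|\nabla\hat A|^2 .
\]
Finally $A=F\hat A/F(\hat A)$ with $F(\hat A)\geq c$, so $|\nabla A|/F\leq C(|\nabla\log F|+|\nabla\hat A|)$.
\end{proof}

In ambient coordinates $\cL=\dot F^{ij}D_iD_j+\langle b,D\rangle$, where $\dot F$ acts on the tangent space of the level set and $b=2\dot F\nabla\log F$. The coefficients are smooth on $\cR$, the second order ones are bounded, and $|b|\leq CF$. For $x\in\cR$ let $Y_s$ be the diffusion with generator $\cL$ starting at $x$, and write $\EE_x$ for its expectation. It moves backwards in time: $u(Y_s)=u(x)-s$. We stop it on $\partial\Omega$, at $s=u(x)$, and define $\mu^x_t$ to be the law of $Y_{u(x)-t}$.

\begin{proof}[Proof of Theorem \ref{mono}]
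Let $\tau_k$ be the first time that $F(Y_s)\geq k$. By Lemma \ref{pointwise}, the process
\begin{equation}\label{submart}
Q(Y_s)-c\int_0^s\frac{|\nabla A|^2}{F^2}(Y_\sigma)\,d\sigma,
\end{equation}
stopped at $\tau_k$, is a submartingale. Indeed, on a small coordinate cylinder $Q$ lies below the classical solution of $\cL\phi=c|\nabla A|^2/F^2$ with the same parabolic boundary values. It\^o's formula applies to that solution, and the strong Markov property joins the cylinders together.

Since $Q$ is bounded, the expectation of the integral in \eqref{submart}, up to time $\min\{\tau_k,u(x)\}$, is at most $C$. By \eqref{identities} we have $\cL\log F\leq C|\nabla A|^2/F^2$, and so
\[
\EE_x\log F\big(Y_{\min\{\tau_k,u(x)\}}\big)\leq\log F(x)+C .
\]
As $F\geq1/L_0$, the probability that $\tau_k\leq u(x)$ tends to zero as $k\to\infty$. Thus \emph{the diffusion almost surely never meets $S$}, and $\mu^x_t$ is a probability measure on $M_t\cap\cR$. Letting $k\to\infty$ in the submartingale inequality proves the theorem.
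\end{proof}

In the same way $(N/F)(x)\leq\int(N/F)\,d\mu_0^x\leq C_0$. By Lemma \ref{ext} the curvatures lie in $\Gamma_0$ throughout $\cR$, so the flow moves with the original speed.

Although the drift $b$ is unbounded, the diffusion respects parabolic scaling.

\begin{lemma}\label{moments}
For $x\in\cR$ and $0\leq s\leq u(x)$,
\[
\EE_x\big(|Y_s-x|^4+|Du(Y_s)|^4\big)\leq C\big(s+|Du(x)|^2\big)^2,\qquad\EE_x|Du(Y_s)|^2\geq cs .
\]
\end{lemma}

\begin{proof}
Because $D^2u$ is bounded, the martingale parts of $Y_s$, $Du(Y_s)$ and $|Du(Y_s)|$ have quadratic variation at most $Cs$, and hence fourth moments at most $Cs^2$. By \eqref{identities}, $Du(Y_s)$ has no drift, which gives its upper bound. The drift of $|Du(Y_s)|$ is at least $cF$, so $\int_0^sF(Y_\sigma)\,d\sigma$ satisfies the same bound. Since $|b|\leq CF$, so does $Y_s-x$. The lower bound follows from $\cL|Du|^2\geq2|Du|\,\cL|Du|\geq c$.
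\end{proof}

\section{Proof of the Main Theorem}

We show first that blow-ups are cylinders, and then that their axes are unique. For $x\in\cR$ put $\Theta_x(s)=\EE_xQ(Y_s)$. This is bounded and non-decreasing in $s$. The set $S$ has no interior, because constants are not supersolutions. For $x\in S$ we can therefore choose, by Helly's theorem, a pointwise limit $\Theta_x$ of functions $\Theta_{x_k}$ with $x_k\in\cR$ and $x_k\to x$.

If $r_j\to0$ and $|Du(x_j)|/r_j\to0$, then by Proposition \ref{reg} a subsequence of $u_{x_j,r_j}$ converges in $C^1_{\rm loc}$ to a function $U$ on $\RR^{n+1}$ with $U(0)=0$, $DU(0)=0$ and $|D^2U|\leq C$. The convergence is smooth on $\{DU\neq0\}$. Theorem \ref{mono} and Lemma \ref{moments} are invariant under rescaling.

On the cylinder $\mathbb S^m\times\RR^{n-m}$, the function $Q$ equals
\[
Q_m=\frac1{c_m^2}+\frac{\sqrt m+m}{c_m}.
\]
This is strictly decreasing in $m$, since $c_m/m$ is non-decreasing by concavity and symmetry.

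\begin{lemma}\label{rigid}
Let $u_j=u_{x_j,r_j}\to U$ as above, and put $\Theta_j(s)=\Theta_{x_j}(r_j^2s)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $U=U_P$ with $P\in\cP_m$, then $\Theta_j(s)\to Q_m$ for all $s>0$.
\item If $\Theta_j(s')-\Theta_j(s)\to0$ for all $0<s<s'$, then $U=U_P$ for some $m\geq m_0$ and $P\in\cP_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x_j\in S$, replace it by a regular point within distance $r_j/j$ which changes $\Theta_j$ by at most $1/j$ at those of the first $j$ positive rationals where it is defined. By monotonicity in $s$, we may thus assume $x_j\in\cR$. Let $Y^j$ be the diffusion of $u_j$, started at $0$.

(a) By Lemma \ref{moments} the laws of $Y^j_s$ are tight. They are supported on $\{u_j=-s\}$, which converges smoothly to a cylinder on compact sets. There $Q\to Q_m$ uniformly; for the term $\oZ$, note that any tangent ball of fixed radius less than that of the cylinder eventually lies in $\{u_j>-s\}$. Since $Q$ is bounded, (a) follows.

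(b) Fix $0<s<s'$. On the regular part of $\{u_j>-s'\}$ define
\[
V_j(y)=\EE_y\int_0^{u_j(y)+s'}\frac{|\nabla A|^2}{F^2}(Y_\sigma)\,d\sigma .
\]
By Theorem \ref{mono} and the Markov property, $0\leq V_j\leq C$, $\cL V_j=-|\nabla A|^2/F^2$, and
\[
\EE\,V_j(Y^j_s)\leq C\big(\Theta_j(s')-\Theta_j(s)\big)\to0 .
\]
By Lemma \ref{moments} and the inequalities of Paley--Zygmund and Chebyshev, $Y^j_s$ lies in $\{|y|\leq C\sqrt s,\ |Du_j|\geq c\sqrt s\}$ with probability at least $c$. So this set contains points $y_j$ with $u_j(y_j)=-s$ and $V_j(y_j)\to0$. Interior estimates allow us to pass to a limit. We obtain a point $y_*$ with $|y_*|\leq C\sqrt s$ and $U(y_*)=-s$, and a smooth function $V\geq0$ on $\{DU\neq0,\ U>-s'\}$, such that
\[
\cL V=-|\nabla A|^2/F^2,\qquad V(y_*)=0 .
\]
By the strong maximum principle, $V$ vanishes at every point which can be reached from $y_*$ in this set by a path along which $U$ is non-increasing. Hence $\nabla A=0$ at all such points.

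Let $\Sigma$ be the component of $\{U=-s,\ DU\neq0\}$ containing $y_*$. On $\Sigma$ the function $|DU|=1/F$ is constant, so $\Sigma$ is closed in $\RR^{n+1}$. A complete connected hypersurface with parallel second fundamental form is a plane or a round cylinder \cite{La}, and the curvatures of $\Sigma$ lie in $\Gamma_0$. Thus $\Sigma=\{|P(y-a)|=\rho\}$ with $P\in\cP_m$ and $m\geq m_0$, and $\nu$ points away from the axis. Moreover $\rho=c_m|DU(y_*)|\leq C\sqrt s$, and we can take $|a|\leq C\sqrt s$.

Now move $\Sigma$ along $-DU/|DU|^2$. This is possible for a definite time, since $DU$ is Lipschitz. On the resulting hypersurfaces $\partial_t\nu=\nabla F=0$, so they are coaxial cylinders. Their radii increase, and so does $|DU|$, so the motion continues down to the level $-s'$. Therefore
\[
U(y)=-s+\frac{\rho^2-|P(y-a)|^2}{2c_m}
\]
wherever the right side lies in $(-s',-s]$. Let $s\to0$ and $s'\to\infty$ along a sequence for which $m$ is constant and $P$ converges. This gives $U=U_P$ off $\ker P$, and so everywhere.
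\end{proof}

For $x\in S$ the limit $\Theta_x(0+)$ exists. By Lemma \ref{rigid} it equals some $Q_m$, and every subsequential limit of $u_{x,r}$ as $r\to0$ is $U_P$ with $P\in\cP_m$. We define $S_m=\{x\in S:\Theta_x(0+)=Q_m\}$.

\begin{lemma}\label{strata}
Let $x_j\in S_m$ converge to $x_0\in S_{m'}$. Then $m'\leq m$. If $m'=m$ and $r_j\to0$, every subsequential limit of $u_{x_j,r_j}$ is $U_P$ for some $P\in\cP_m$.
\end{lemma}

\begin{proof}
Choose $\rho_j\to0$ with $(r_j+|x_j-x_0|)/\rho_j\to0$. Then $u_{x_j,\rho_j}$ and $u_{x_0,\rho_j}$ have the same limits. By Lemma \ref{rigid}(a), for each $s>0$ and large $j$,
\[
Q_m\leq\Theta_{x_j}(r_j^2s)\leq\Theta_{x_j}(\rho_j^2)\to Q_{m'} .
\]
So $m'\leq m$. If $m'=m$, apply Lemma \ref{rigid}(b), and then (a) to identify the rank.
\end{proof}

Fix $x_0\in S_m$ with $m<n$; for $m=n$ there is no axis to determine. For $x\in S_m$ and $r>0$ let $P(x,r)\in\cP_m$ minimize $\sup_{B_1}|u_{x,r}-U_P|$. By Lemma \ref{strata},
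\begin{equation}\label{close}
u_{x,r}-U_{P(x,r)}\to0\ \text{ in }C^1_{\rm loc}\quad\text{as }(x,r)\to(x_0,0).
\end{equation}
We prove that the flow becomes rotationally symmetric at a geometric rate, which stops the axis from turning. The idea of improving the symmetry through rotational solutions of \eqref{lin} is due to Brendle and Choi \cite{BC}, and was adapted to ancient two-convex solutions of nonlinear flows in \cite{CLV}. Here the measures $\mu^x_t$ remove any need to understand the flow near the axis.

An \emph{axis} is a pair $(\Pi,a)$ with $\Pi\in\cP_m$ and $a=\Pi a$; it represents the plane $a+\ker\Pi$. Its \emph{rotation fields} are $K(y)=J(y-a)$, where $J=\Pi J\Pi$ is skew and $\|J\|\leq1$ in the operator norm. Put $\gamma=1/n$. We call the axis \emph{$\eps$-good at $(x,r)$} if $\|\Pi-P(x,r)\|\leq\frac12$, $|a|\leq1$, and all its rotation fields satisfy
\[
|\langle K,Du_{x,r}\rangle|\leq\eps(1+|y|)^{2+\gamma}\quad\text{on }(\overline\Omega-x)/r .
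\]

\begin{lemma}\label{improve}
There are constants $C_2$ and $\theta\in(0,1)$ with the following property. Let $x_j\to x_0$ in $S_m$, let $r_j,\eps_j>0$ tend to zero, and let $(\Pi_j,a_j)$ be $\eps_j$-good at $(x_j,r_j)$. Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Pi_j-P(x_j,r_j)\to0$;
\item for large $j$ there is an axis $(\Pi_j',a_j')$ which is $\eps_j/2$-good at $(x_j,\theta r_j)$, with $\|\Pi_j'-\Pi_j\|\leq C_2\eps_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to argue along subsequences, with constants independent of the sequence. So assume $u_j=u_{x_j,r_j}\to U_P$ and $(\Pi_j,a_j)\to(\Pi,a)$. Then $\langle J(y-a),Py\rangle=0$ for all $y$ and all skew $J=\Pi J\Pi$; that is, $PJ=JP$ and $PJa=0$. The sum of $J^2$ over an orthonormal basis of such $J$ is a non-zero multiple of $\Pi$, so $P$ commutes with $\Pi$. Since $\|P-\Pi\|<1$, we get $P=\Pi$, and then $a=0$. This proves (a).

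Apply rigid motions tending to the identity so that every axis becomes $(P,0)$. Write $y=(\xi,\zeta)\in\RR^{m+1}\times\RR^{n-m}$ with $\xi=Py$, and put $\rho=|\xi|$ and $K_J=(J\xi,0)$. The functions $\eps_j^{-1}\langle K_J,Du_j\rangle$ solve $\cL v=0$ and are bounded by $2(1+|y|)^{2+\gamma}$. Along a subsequence they converge smoothly on $\{\xi\neq0\}$ to solutions $v_J$ of the corresponding equation on the shrinking cylinder,
\[
\partial_tv=\frac{c_m}{m\rho^2}\Delta_{\mathbb S^m}v+\beta\Delta_\zeta v,\qquad t=-\frac{\rho^2}{2c_m}<0 .
\]
Here $\beta>0$ is the eigenvalue of $\dot F$ in the flat directions.

Expand $v_J$ in spherical harmonics. The component of degree zero vanishes, because $\langle K_J,Du_j\rangle$ has mean zero on each sphere where $\rho$ and $\zeta$ are constant. A coefficient of degree $l$ has the form $\rho^{k_l}\psi(\zeta,t)$, where $k_l=l(l+m-1)/m$ and $\psi_t=\beta\Delta\psi$. The function $\psi$ grows polynomially in $\zeta$, and for $\tau\geq1$
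\[
|\psi(\zeta,-\tau)|\leq C\tau^{-k_l/2}(\sqrt\tau+|\zeta|)^{2+\gamma}.
\]
Represent $\psi$ by the heat kernel from time $-\tau$, and let $\tau\to\infty$. If $l\geq2$ then $k_l\geq2+2/m>2+\gamma$, so $\psi=0$. If $l=1$ then $k_l=1$ and $|D^2\psi|=O(\tau^{(\gamma-1)/2})$, so $\psi$ is affine in $\zeta$ and independent of $t$.

Write the degree one component of $u_j$ as $\langle\xi,g_j(\rho,\zeta)\rangle$. That of $\langle K_J,Du_j\rangle$ is then $\langle J\xi,g_j\rangle$. Hence $Jg_j/\eps_j$ converges to an affine function of $\zeta$ for every $J$. Summing $J^2$ over a basis, we see that $g_j/\eps_j$ converges to an affine function $b+T\zeta$. Therefore
\[
v_J=\langle J\xi,b+T\zeta\rangle\quad\text{for all }J,\qquad|b|+\|T\|\leq C .
\]

We remove these terms by moving the axis. The Killing field $K_0=c_m(b+T\zeta,-T^*\xi)$ satisfies $K_0U_P=-\langle\xi,b+T\zeta\rangle$. Since $K_JU_P=0$, we have $[K_0,K_J]U_P=v_J$. The image of the axis under $\exp(\eps_jK_0)$ has rotation fields
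\[
K_J'=K_J-\eps_j[K_0,K_J]+O\big(\eps_j^2(1+|y|)\big).
\]
As $|Du_j|\leq C(1+|y|)$, the functions $v_j'=\eps_j^{-1}\langle K_J',Du_j\rangle$ are bounded by $C(1+|y|)^{2+\gamma}$. They tend to zero locally uniformly on $\{\xi\neq0\}$, and uniformly in $\|J\|\leq1$.

In fact $v_j'\to0$ uniformly on all of $B_1$. At singular points $v_j'=0$. Fix $\tau>1+\sup_j\sup_{B_1}|u_j|$. For each $j$ the function $v_j'$ is bounded and satisfies $\cL v_j'=0$, and the diffusion avoids the singular set. So at a regular point $y\in B_1$,
\[
v_j'(y)=\EE_y\,v_j'\big(Y_{u_j(y)+\tau}\big).
\]
The random point lies on $\{u_j=-\tau\}$, and $v_j'\to0$ uniformly on bounded parts of this level set. Its fourth moment is uniformly bounded by Lemma \ref{moments}, and $2+\gamma<4$. So the expectation tends to zero uniformly in $y$.

Consequently, for any fixed $\theta\in(0,1)$ and all large $j$,
\[
|\langle K_J',Du_j\rangle|\leq C\eps_j(\theta+|y|)^{2+\gamma},
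\]
with $C$ independent of $\theta$. This persists, with a larger $C$, when we undo the initial rigid motions. After rescaling by $\theta$ the right side becomes $C\theta^\gamma\eps_j(1+|y|)^{2+\gamma}$, and we choose $\theta$ with $C\theta^\gamma\leq\frac12$. The other two conditions for a good axis hold for large $j$, since the new axes tend to $(P,0)$ and $P(x_j,\theta r_j)\to P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) was proved in Sections \ref{sec:weak}--\ref{sec:mono}. For $m=n$, part (ii) is Lemma \ref{strata}. Let $m<n$. Arguing by contradiction, we see that the conclusion of Lemma \ref{improve}(b) holds for every $\eps$-good axis at $(x,r)$, once $|x-x_0|$, $r$ and $\eps$ are small enough.

Take any $x_j\to x_0$ in $S_m$ and any $0<s_j\leq r_j\to0$. By \eqref{close} and the bound $|Du_{x,r}(y)|\leq C|y|$, the axis $(P(x_j,r_j),0)$ is $\eps_j$-good at $(x_j,r_j)$ for some $\eps_j\to0$. Improve it $k_j$ times, where $\theta^{k_j+1}r_j<s_j\leq\theta^{k_j}r_j$. The result is $\eps_j$-good at $(x_j,\theta^{k_j}r_j)$, and its projection is within $2C_2\eps_j$ of $P(x_j,r_j)$. By Lemma \ref{improve}(a), \eqref{close} and the homogeneity of $U_P$,
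\begin{equation}\label{cauchy}
P(x_j,s_j)-P(x_j,r_j)\to0 .
\end{equation}
With $x_j=x_0$ this shows that $P(x_0,r)$ has a limit $P$ as $r\to0$. Given general $x_j\to x_0$ and $s_j\to0$, choose $r_j\to0$ with $(s_j+|x_j-x_0|)/r_j\to0$. Then $P(x_j,r_j)\to P$, and \eqref{cauchy} gives $P(x_j,s_j)\to P$. This proves (ii).

In particular $Du$ is differentiable at $x_0$, and \eqref{arrival} holds there for any unit vector $\nu$ in the range of $P$. So $u$ is a solution in the stated class. For any two solutions in this class, the matrices appearing in \eqref{arrival} are bounded and have $F=1$, so their eigenvalues lie in $\Gamma_0$ if $C_0$ is large. Both are then viscosity solutions for the same extension $\hat F$, and they coincide by comparison.

The compactness in (iii) follows from Lemma \ref{strata}. For $x_0\in S_m$, the intersection $E$ of $S_m$ with a small closed ball about $x_0$ is therefore compact. By (ii), $D^2u$ is continuous on $E$. Taking $r=|y-x|$ in (ii) and using $Du(y)=0$, we also find that $|D^2u(x)(y-x)|=o(|y-x|)$ uniformly for $x,y\in E$. Whitney's extension theorem gives a $C^1$ map $\Phi:\RR^{n+1}\to\RR^{n+1}$ with $\Phi=0$ and $D\Phi=D^2u$ on $E$. Near $x_0$, the map $P\Phi$ is a submersion into the range of $P$. Its zero set is a $C^1$ submanifold of dimension $n-m$ which contains the nearby part of $S_m$. Finitely many such pieces cover $S_{m_0}$ and countably many cover the other strata, so $\cH^{n-m_0}(S)<\infty$.
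\end{proof}

\section{Conclusions and remarks}

\begin{enumerate}[label={(\arabic*).}]
\item The dimension $d=n-m_0$ is optimal for every speed satisfying (H). If $d\geq1$, a thin tube about a round $d$-sphere is an admissible initial domain. Its singular set is non-empty, and is $SO(d+1)$-invariant by uniqueness, so it contains a $d$-sphere. Also $C^{1,1}$ cannot in general be replaced by $C^2$, even for $F=H$ \cite{CM4}.

\item Theorem \ref{main}(i) gives information on the smooth flow as well. It contains the estimates $|\nabla^kA|\leq C_kF^{k+1}$, which in \cite{BH} were obtained for the two-harmonic mean with the help of a convexity estimate. By Taylor's formula, the bound on $D^2u$ also gives exterior tangent balls of radius $c/F$.

\item For $F=H$ the argument is a new proof of the results on tangent flows, singular sets and arrival times of mean convex flows quoted in the introduction. It uses neither Huisken's formula nor a \L ojasiewicz inequality. Other proofs of the uniqueness of cylindrical tangent flows for the mean curvature flow are given in \cite{BL,Gh}; like \cite{CM1}, they do not require mean convexity.

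\item We have classified tangent flows, but not the limits of arbitrary blow-up sequences, and we make no claim that those are convex. Convex speeds and Riemannian ambient spaces are also not treated here.
\end{enumerate}

\end{document}
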